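\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{question}{Question}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Higher rank instantons and contractible fillings of homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no algorithm decides whether a homology three-sphere bounds a smooth contractible four-manifold, even among those that bound a homology ball. The same holds for bounding a simply connected definite manifold, or a homotopy two-sphere. The main tool is an obstruction to definite fillings that comes from $\SU(N)$ instantons and is uniform in $N$.
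\end{abstract}

\maketitle

Which homology three-spheres bound a contractible four-manifold, and which bound an acyclic one? This is Problem $4.2$ in Kirby's list \cite{Kir}. Topologically, every homology sphere bounds a contractible manifold \cite{Fre}. In the smooth category, where we work, Floer theory supplies many obstructions. Lin \cite{Lin} studied the Manolescu correction terms of Dehn surgeries with this problem in view, along with two related ones: whether every homology sphere is homology cobordant to a surgery on a knot in $S^3$, and whether every four-manifold homotopy equivalent to $S^2$ has a \textsc{pl} spine. Both have since been answered in the negative (\cite{NST}, \cite{LL}).

The two halves of Kirby's problem are different. Taubes \cite{Tau} showed that if $P$ is the Poincar\'e sphere, then $P\#\bar P$ bounds no simply connected definite manifold, although it bounds a homology ball. His theorem has been extended in several directions, all using $\SU(2)$ or $\mathrm{SO}(3)$ connections (\cite{Dae}, \cite{NST}, \cite{ST}, \cite{McD}, \cite{ADHLP}). One may hope that enough obstructions will eventually add up to a complete criterion.

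\begin{question}
Is there an algorithm that decides whether a homology sphere bounds a contractible four-manifold?
\end{question}

We show that there is none. Manifolds are given by triangulations or Kirby diagrams, and a four-manifold with $b_2=0$ counts as definite.

\begin{thm}\label{main}
Consider a property of homology spheres that holds for those bounding a contractible four-manifold, and fails for those bounding no simply connected definite four-manifold. No algorithm decides this property, even if the homology sphere is given together with a homology ball that it bounds.
\end{thm}

\begin{cor}\label{list}
Each of the following properties of a homology sphere $Y$ is undecidable:
\begin{enumerate}
\item $Y$ bounds a contractible four-manifold;
\item $Y$ bounds a simply connected definite four-manifold;
\item $Y$ bounds a four-manifold homotopy equivalent to $S^2$;
\item there is a simply connected homology cobordism from $Y$ to a surgery on a knot in $S^3$.
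\end{enumerate}
In particular, the least second Betti number of a simply connected filling is not computable.
\end{cor}

Our examples are trivial in the homology cobordism group, so their correction terms vanish. We do not settle whether bounding a homology ball is decidable.

\medskip
The difficulty in Theorem \ref{main} is that one must exclude all fillings of $Y$, and not only a given one. A presentation is \textit{balanced} if it has as many relators as generators. A \textit{thickening} of it is a four-dimensional handlebody with one $0$-handle, a $1$-handle for each generator, and a $2$-handle reading each relator. If the presentation is balanced and its group $\Gamma$ is perfect, then every thickening is a homology ball, and the fundamental group of its boundary surjects onto $\Gamma$. The next result says that the boundary of a suitable thickening remembers $\Gamma$.

\begin{thm}\label{force}
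Every balanced presentation of a perfect group $\Gamma$ has a thickening whose boundary $Y$ has the following property. If $W$ is negative definite with $\partial W=Y$ and $H_1(W;\Z)=0$, then the kernel of $\pi_1(Y)\to\pi_1(W)$ dies under every homomorphism from $\Gamma$ to a sofic group. In particular, if $\Gamma$ is sofic, the image of $\pi_1(Y)$ in $\pi_1(W)$ surjects onto $\Gamma$.
\end{thm}

Sofic groups include all amenable and all residually finite groups. Thus $\Gamma$ need not have any nontrivial linear representation. The proof perturbs the anti-self-duality equation so as to force an \textit{approximate} unitary representation of $\Gamma$ to extend over $W$. The perturbation is a variant of the holonomy perturbations of Donaldson, Floer and Taubes, which Kronheimer \cite{Kro} used in higher rank (see also \cite{DIS} for applications of rank three). The new point is an energy estimate that does not depend on the rank.

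It was recently proved that triviality of balanced presentations is undecidable \cite{Two}. We need the nontrivial groups in such a family to be visible to Theorem \ref{force}, so we prove the following refinement.

\begin{prop}\label{groups}
There is an algorithm that takes a finite presentation of a group $\Lambda$ and a word $w$, and returns a balanced presentation of a perfect group $\Gamma_w$ such that:
\begin{enumerate}
\item if $w=1$ in $\Lambda$, then $\Gamma_w$ is trivial;
\item if $\Lambda$ is sofic and $w\neq1$, then $\Gamma_w$ has a nontrivial homomorphism to a sofic group.
\end{enumerate}
\end{prop}

The scheme is that of Adian and Rabin. Only the sofic quotient is claimed as new; we claim no priority for the idea of packing many relations into one relator over a Baumslag--Solitar group.

\vspace{0.3cm}
\textit{Organization of the paper. }Section \ref{review} collects the facts we need. In Section \ref{energy} we construct the thickening and the perturbation, and prove the energy estimate. In Section \ref{existence} we solve the perturbed equation and prove Theorem \ref{force}. Section \ref{examples} contains the presentations and the proof of Theorem \ref{main}.

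\vspace{0.5cm}
\section{A quick review of instantons and sofic groups}\label{review}

For matrices we write $\langle X,Y\rangle=\mathrm{Re}\tr(XY^*)$ and $|X|^2=\langle X,X\rangle$. A \textit{contraction} has operator norm at most one. The symbol $\|\cdot\|$ is the $L^2$ norm. For a connection $A$ on an $\SU(N)$ bundle $E$ over a closed four-manifold,
\[
\int\langle F_A\wedge F_A\rangle=\|F_A^+\|^2-\|F_A^-\|^2=-8\pi^2c_2(E).
\]
The holonomy $H$ around the boundary of a singular disc $f$ satisfies $|H-1|\leq\int|f^*F_A|$. Connections are of class $L^p_1$ for a fixed $p>4$, hence continuous. We use three standard facts.

\begin{enumerate}
\item[(I1)] Let $A_i$ be connections on a fixed bundle with $F^+_{A_i}$ bounded in $L^\infty$. After gauge transformations, a subsequence converges locally uniformly, away from finitely many points, to a connection on a new bundle. The energy lost at each of these points is $8\pi^2$ times a positive integer, its \textit{multiplicity}, and $c_2$ drops by the sum of the multiplicities. The same holds locally for anti-self-dual connections of bounded energy, with smooth convergence (\cite[\S4.4]{DK}, \cite[\S3]{Kro}).
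\item[(I2)] Suppose the $A_i$ are anti-self-dual near a point of multiplicity $\mu$, and the metric is flat there. Along a subsequence, there are centers $x_i$ converging to that point and scales $\lambda_i\to0$ as follows. The rescaled connections converge as in (I1) to an instanton on $\R^4$ of charge $\mu'$, with multiplicities $\mu_j<\mu$ and $\mu'+\sum\mu_j=\mu$. Moreover, for constants $C,r_0$,
\[
|F_{A_i}(x)|\leq C(1+\lambda_i^2|x-x_i|^{-4})\quad\text{when }C\lambda_i\leq|x-x_i|\leq r_0.
\]
This is the first step of bubble tree convergence, with the decay estimate on the neck (\cite{Fee}, \cite[\S7.3]{DK}, \cite{Rad}).
\item[(I3)] An instanton of charge $\mu$ on $\R^4$ is the sum of a trivial connection and one of rank at most $2\mu$. This follows from the ADHM description \cite[\S3.3]{DK}.
\end{enumerate}

Solvable groups are sofic. Soficity is preserved by direct products, by finite extensions, and by amalgams and HNN extensions over finitely generated abelian subgroups (\cite{ES1}, \cite{CD}, \cite{ES2}). Suppose a word $\gamma$ survives under a homomorphism from $\langle x_1,\dots,x_m\mid R_1,\dots,R_m\rangle$ to a sofic group. By the definition of soficity, for each $\varepsilon>0$ there are $N\geq3$ and $g\in\SU(N)^m$ with
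\begin{equation}\label{sofic}
|R_j(g)-1|\leq\varepsilon\sqrt N\ \text{ for all }j,\qquad|\gamma(g)-1|\geq\sqrt N .
\end{equation}
Here one takes two copies of each permutation matrix, to make the determinant one.

\medskip
To control holonomy by the $L^2$ norm of the curvature, we average over families. A \textit{random} path or surface is a measurable family of uniformly Lipschitz maps from a fixed compact domain, indexed by a probability space. We write $\E$ for the expectation. The family is \textit{diffuse} if the image of each point of the domain is distributed with a uniformly bounded density. A random surface $f$ is \textit{spread} if
\[
\E\Big(\int|f^*\eta|\Big)^2\leq C\|\eta\|^2
\]
for all two-forms $\eta$. By the Cauchy--Schwarz inequality, diffuse surfaces are spread. Diffuse paths and surfaces miss any given point almost surely.

\begin{lemma}\label{fill}
In a compact four-manifold with corners, a diffuse loop that is null-homotopic bounds a diffuse disc.
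\end{lemma}
\begin{proof}
In a convex chart, the cone on a diffuse map from an independent uniform point is diffuse. Indeed, $(1-s)X+sY$ has bounded density, uniformly in $s$, when $X$ and $Y$ are independent with bounded densities.

The loops form a precompact family. Hence, after dividing the probability space into finitely many pieces, we may assume that they are all close to one loop. Take a fine triangulation of a null-homotopy of that loop. Replace its interior vertices by independent uniform points nearby, and fill in the interior edges and then the triangles by coning.
\end{proof}

\vspace{0.5cm}
\section{The forcing term and its energy}\label{energy}

Fix a balanced presentation $\langle x_1,\dots,x_m\mid R_1,\dots,R_m\rangle$ of a perfect group $\Gamma$. Let $\mathsf F$ be the free group on the $x_i$ and $\mathsf N$ the normal closure of the $R_j$. The matrix of exponent sums is invertible over $\Z$, so there are words $y_i\in x_i\mathsf N$ whose exponent sums all vanish. Modulo $[\mathsf F,\mathsf N]$, the group $\mathsf N$ is generated by the central elements $R_j$, whose exponent sums are independent. Hence
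\[
R_j(y)\in\mathsf N\cap[\mathsf F,\mathsf F]=[\mathsf F,\mathsf N].
\]
We may therefore write each $R_j(y)$ as a product of conjugates of elements $[x_i,R_l]^{\pm1}$.

\medskip
\textit{The thickening. }Let $\phi_i:S^2\times[-2,2]^2\to S^4$ parametrize disjoint tubes around an $m$-component trivial link. Write $w=(w_1,w_2)$ for the second coordinate, and put
\[
Q=[-1,1]^2,\qquad T=\bigcup_i\phi_i(S^2\times\operatorname{int}Q),\qquad L_i=\phi_i(S^2\times[-2,-1]\times[-2,2]).
\]
Fix a ball $\B$ outside the tubes, and arcs from $\B$ to the simply connected sets $L_i$, so that the corresponding meridians identify $\pi_1(S^4\setminus T)$ with $\mathsf F$. We compose paths so that parallel transport is a homomorphism.

For each factor $[x_i,R_l]^{\pm1}$ above, join two normal squares of the $i$th tube by a band. Choose its core to have both ends on $L_i$ and to represent $R_l$. Twist the band so that the two squares get opposite orientations. The result is a disc whose boundary is conjugate to $[x_i,R_l]^{\pm1}$. We take these discs disjoint, with neighborhoods
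\[
\Delta\times D_4,\qquad\Delta=[-6,6]\times[-3,3],\qquad D_r=\{\zeta\in\C:|\zeta|\leq r\},
\]
which we call \textit{clasps}. A clasp meets the tubes only in the points
\begin{equation}\label{clasp}
\phi_i(p,w)=\big(\pm(3+w_1),\,w_2,\,\zeta_\pm(p)\big),\qquad p\in D^\pm .
\end{equation}
Here $D^\pm\subset S^2$ are disjoint round discs. The maps $\zeta_\pm:D^\pm\to D_4$ are diffeomorphisms of opposite orientations that take geodesics to segments.

Embed a $1$-handlebody $H$ whose $1$-handles represent the $y_i$, away from the tubes, the clasps and $\B$. Choose a link in $\partial H$ that reads the relators. Removing a neighborhood of a graph does not change the fundamental group of a four-manifold. So the components of the link bound immersed discs, outside $\operatorname{int}H$ and $\B$, that meet the tubes and clasps exactly in the discs $\Delta\times\{0\}$.

Blow up all the double points, and one more point on each disc outside the clasps, using copies of $\overline{\mathbb{CP}}{}^2$. We obtain a negative definite manifold $Z_0$, containing the union $K$ of $H$ and disjoint embedded discs. Let $X_0$ be a regular neighborhood of $K$ that meets each clasp in $\Delta\times D_3$ and meets the tubes nowhere else. Put
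\[
O=Z_0\setminus(\operatorname{int}X_0\cup T).
\]
The additional exceptional spheres kill the meridians of the discs. Therefore
\[
\pi_1(O)\cong\pi_1(Z_0\setminus T)=\mathsf F.
\]
Fix a metric on $Z_0$ that is Euclidean on $\B$ and on the clasps.

Now let $n\geq2$. In every clasp, divide $Q\times D_{1/n}$ into $n^2$ \textit{boxes} similar to $Q\times D_1$, and blow up the center of each box. Give the boxes rescaled copies of a fixed metric. Call the result $Z_n$, and let $X$ be a very thin neighborhood of the proper transform of $K$. This is a thickening of the presentation, and $n$ only changes its framings. Given $W$ as in Theorem \ref{force}, for $Y=\partial X$, put
\[
Z=(Z_n\setminus\operatorname{int}X)\cup_YW,
\]
and extend the metric over $W$. Then $H_1(Z;\Z)=0$ and $b^+(Z)=0$.

\medskip
\textit{A family of spheres. }In the blow-up of $Q\times D_1$, the complement of a thin neighborhood of the proper transform of $Q\times\{0\}$ is simply connected. For uniform $z\in Q$ and $r\in(1/2,1)$, the randomly rotated circle $\{z\}\times\partial D_r$ is a diffuse loop in it. Fill this loop by Lemma \ref{fill}, add the annulus $r\leq|\zeta|\leq1$, and rescale into the boxes. For uniform $z\in Q$ this gives a random \textit{cap} $c_z:D_{1/n}\to Z_n\setminus X$, with $c_z(\zeta)=(z,\zeta)$ on the boundary. The point $z$ falls in each box with probability $n^{-2}$, and $\|\eta\|$ is scale invariant. So
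\begin{equation}\label{caps}
\E\Big(\int|c_z^*\eta|\Big)^2\leq Cn^{-2}\|\eta\|^2 .
\end{equation}

Fix a smooth monotone function $\chi$, equal to $0$ on $[0,1]$ and to $3$ on $[2,4]$. For uniform $w\in Q$, define a random sphere $f_w$ by modifying $\phi_i(\cdot,w)$ on each $D^\pm$. Writing $\zeta=\zeta_\pm(p)$, we set
\[
f_w(p)=\begin{cases}\big(\pm(\chi(|\zeta|)+w_1),\,w_2,\,\zeta\big)&\text{if }|\zeta|\geq1/n,\\ c_{(\pm w_1,w_2)}(\zeta)&\text{if }|\zeta|\leq1/n.\end{cases}
\]
The spheres are spread, with a constant independent of $n$, because off the caps $(p,w)\mapsto f_w(p)$ is the restriction of a fixed immersion. Put $\bar w=(-w_1,w_2)$. Over $|\zeta|\leq1$, the $+$ sheet of $f_w$ coincides with the $-$ sheet of $f_{\bar w}$, with the opposite orientation.

\medskip
\textit{The forcing term. }Fix a ball $B_0\subset\B$ whose closure misses the center of $\B$. Consider the following data:
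\begin{itemize}
\item a connection $A$ on an $\SU(N)$ bundle $E\to Z$, with curvature $F$;
\item a measurable section $u$ of $\mathrm{Hom}(\C^N,E)$ over $B_0$, whose values are contractions;
\item matrices $g_i=\exp\xi_i\in\SU(N)$, with $\xi_i\in\su(N)$ of operator norm at most $2\pi$.
\end{itemize}
Every element of $\SU(N)$ has such a logarithm.

Let $S_i^\circ\subset S^2$ be the complement of all the discs $|\zeta_\pm|\leq3$. Let $p\in S^\circ_i$ be a random point with bounded density, independent of $w$. A \textit{standard frame} at $\phi_i(p,w)$ is the parallel transport $U$ of $u(b)$ along a diffuse path of the following kind. It starts at some $b\in B_0$ and runs in $O$ to a point $\phi_i(p,(w_1',w_2))\in L_i$, in the homotopy class given by the chosen arc to $L_i$. Then it continues in the $w_1$ direction.

Choose a uniform pole $q$ in a small disc of $S_i^\circ$. Fix a standard frame $U$ at $f_w(q)$, and a reference half great circle from $-q$ to $q$. For $p\neq\pm q$, let $P_1$ be transport along the image of the geodesic from $q$ to $p$. Let $P_2$ be transport along its continuation to $-q$, followed by the reference arc. Define
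\[
\Xi(p)=\Pi\big(P_1\,U\xi_iU^*\,P_2\big),
\]
where $\Pi$ is orthogonal projection to $\su(E)$. The function $\mathrm{Re}\tr(U\xi_iU^*P_2P_1)$ depends only on the longitude of $p$. Integrating its derivative around the circle of longitudes, with the formula for the variation of holonomy, gives
\begin{equation}\label{exact}
\int_{S^2}\langle f_w^*F,\Xi\rangle=0 .
\end{equation}

The \textit{forcing term} is the $\su(E)$-valued two-form $\sigma=\sigma(A,u)$ defined by
\[
\int_Z\langle\eta\wedge\sigma\rangle=\sum_i\E\int_{S^2\setminus\text{caps}}\langle f_w^*\eta,\Xi\rangle .
\]
At each point it is a sum of at most two terms $\pm\frac14\E(\Xi\mid w)\,dw_1\wedge dw_2$. So $\sigma$ is bounded in $L^\infty$, independently of $A$ and $u$. It vanishes on $O$, on $W$ and in the boxes. The function $w_2$ is the same on both sheets of a clasp. Consequently
\begin{equation}\label{null}
\langle\sigma\wedge\sigma\rangle=0,\quad\text{and $\sigma$ vanishes on surfaces on which $w_2$ is constant.}
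\end{equation}

\medskip
\textit{The estimate. }Put $G=F-\sigma$ and $d=\max_j|R_j(g)-1|$. For independent uniform points $b,b'\in B_0$, with $P_{b'b}$ the transport along the segment from $b'$ to $b$, put
\[
\ell(u)=\E\tr(1-u(b)^*u(b)),\qquad V(u)=\E|u(b)-P_{b'b}u(b')|^2,
\]
\[
e^2=\|G\|^2+\ell(u)+V(u).
\]
For random matrices we write $M\approx M'$ if $\E|M-M'|^2\leq Ce^2$. Here $C$ may depend on the fixed choices and the random paths used, but \textit{not on $n$, $W$, $N$, $A$, $u$ or $g$}. Since $0\leq1-u^*u\leq1$, we have $u^*u\approx1$. By (\ref{null}), $F$ and $G$ agree on the spheres $f_w$, so
\begin{equation}\label{area}
\textstyle\int|f_w^*F|\approx0.
\end{equation}
All the inequalities below are continuous in $A$, so we may assume $A$ smooth when proving them.

\begin{lemma}\label{holonomy}
For a suitable orientation of $S^2$, the following hold.
\begin{enumerate}
\item $\Xi(p)\approx U'\xi_iU'^*$ for every standard frame $U'$ at $\phi_i(p,w)$.
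\item If a diffuse path $c$ in $O$, with ends in $B_0$, represents $\gamma\in\mathsf F$, then $P_c\,u(c(0))\approx u(c(1))\,\gamma(g)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\gamma=1$, statement (2) follows from Lemma \ref{fill} and the definition of $V(u)$, after joining both ends of $c$ to an independent point of $B_0$. In particular, any two standard frames at the same point agree up to $\approx$.

Let $c$ be a broken geodesic from $q$ to $p$ in $S^2$, with a bounded number of segments. The loops it forms with the paths defining $P_1$ and $P_2$ bound boundedly many geodesic triangles. Hence
\begin{equation}\label{sphere}
\big|\Xi(p)-P_{f_w\circ c}\,U\xi_iU^*P_{f_w\circ c}^{-1}\big|\leq C\Big(\int|f_w^*F|+|1-U^*U|\Big).
\end{equation}
The last term accounts for the trace removed by $\Pi$. For (1), take $c$ diffuse in $S_i^\circ$. Push $\phi_i(c,w)$ in the $w_1$ direction into $L_i$. This sweeps out a diffuse strip, on which $\sigma$ vanishes by (\ref{null}). So $P_{f_w\circ c}U$ agrees up to $\approx$ with a standard frame, and (1) follows from (\ref{area}) and (\ref{sphere}).

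For (2) it now suffices to treat one diffuse representative of each $x_i$. Take $p$ uniform in a small disc of $S_i^\circ$. In $\phi_i(\{p\}\times[-2,2]^2)$ take a rectangle containing $Q$, whose sides are in independent uniform positions. Let $v$ be the transport of $u(b)$ to its lower left corner, along a diffuse path in the chosen class. Trivialize $E$ on the rectangle by transport up the left side and then horizontally. In this trivialization $v$ is a standard frame at the points of $Q$. By (1), the curvature on the rectangle is
\[
\pm\tfrac14\mathbf 1_Q\,v\xi_iv^*\,dw_1\wedge dw_2,
\]
up to an error whose integrated norm is $\approx0$. Apply the variation formula to the parts of the rectangle below a given height. By Duhamel's formula, the boundary holonomy is $\approx\exp(\pm v\xi_iv^*)$. We orient $S^2$ so that the sign is positive. Finally $(v\xi_iv^*)v\approx v\xi_i$, so Duhamel's formula also gives $\exp(v\xi_iv^*)v\approx vg_i$.
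\end{proof}

\begin{prop}\label{estimate}
There is a constant $C_0$, independent of $n,W,N,A,u$ and $g$, such that
\begin{equation}\label{key}
\Big|\int_Z\langle F\wedge\sigma\rangle\Big|\leq\frac{C_0}{n}\,(e+d)\,e .
\end{equation}
Moreover, every element of the kernel of $\pi_1(Y)\to\pi_1(W)$ has its image in $\Gamma$ represented by a word $\gamma$ such that
\begin{equation}\label{dies}
|\gamma(g)-1|\leq C_\gamma(e+d),
\end{equation}
where $C_\gamma$ may depend on $n$ and $W$, but not on $N,A,u$ or $g$.
\end{prop}
\begin{proof}
By (\ref{exact}), the integral is minus the contribution of the caps. In a clasp, pair the $+$ cap of $f_w$ with the $-$ cap of $f_{\bar w}$. They are the same map $c_w$, with opposite orientations. So the clasp contributes
\[
\pm\,\E\int\langle c_w^*F,\Xi_+-\Xi_-\rangle,
\]
where $\Xi_\pm$ are the values of $\Xi$ on the two sheets. We have $F=G$ in the boxes. By (\ref{caps}) and Cauchy--Schwarz, it is enough to show that
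\begin{equation}\label{mismatch}
\E\sup|\Xi_+-\Xi_-|^2\leq C(e+d)^2 .
\end{equation}

Take $\zeta_1$ uniform with $7/2<|\zeta_1|<4$. Let $U_\pm$ be standard frames at the corresponding points of the two sheets. Transport them radially along the sheets to $|\zeta|=1$, where the sheets meet, and then along segments of $D_1$, where the sheets coincide. By (\ref{sphere}) and the proof of Lemma \ref{holonomy}(1), $\Xi_\pm$ is $\approx$ the transport of $U_\pm\xi_iU_\pm^*$, uniformly over the cap.

It remains to compare the two frames at $|\zeta|=1$. The two radial paths bound a plane region together with the straight segment joining their outer ends. On this region $w_2$ and $\arg\zeta$ are constant, and $|\zeta|\geq1$. These regions are spread, and $\sigma$ vanishes on them. So we may compare $U_+$ and $U_-$ along the straight segment instead. The middle of that segment lies in $O$ and is parallel to the core of the band, which represents $R_l$. By Lemma \ref{holonomy}(2), the transport of $U_+$ is $\approx U_-R_l(g)^{\pm1}$. Conjugation by $R_l(g)^{\pm1}$ moves $\xi_i$ by at most $4\pi d$. This proves (\ref{mismatch}).

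For the second statement, represent the given element by a loop in the part of $Y$ that lies on the $1$-handlebody, and let $\gamma$ be the word it reads. Pushing it outwards gives a loop in $O$ that represents a conjugate of $\gamma(y)$. This loop is null-homotopic in a fixed compact region of $Z$ on which $\sigma$ vanishes. By Lemmas \ref{fill} and \ref{holonomy}(2), and since $u^*u\approx1$, we get $|\gamma(y(g))-1|\leq C_\gamma e$. Finally $|y_i(g)-g_i|\leq Cd$, because $y_i\in x_i\mathsf N$.
\end{proof}

\vspace{0.5cm}
\section{Solving the equation in every rank}\label{existence}

Fix $N\geq3$ and $g$. We solve $G^+=0$ by a degree argument on framed connections. The section $u$ must be built from the framing with some care, because an instanton can bubble off at any point.

Let $I$ be a segment, parametrized by $[0,1]$. A \textit{$k$-frame} along $I$ is a section of the form
\[
v(s)=P_{0s}\,v_0\prod_{j:\,s_j\leq s}U_j,\qquad0\leq s_1\leq\dots\leq s_k\leq1 .
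\]
Here $v_0$ is an $\SU(N)$ frame at the initial point, and each $U_j$ is a unitary matrix that is the identity on the complement of a two-dimensional subspace. Such a subspace together with $U_j$ ranges over a compact manifold of dimension $4N-4$. So the jumps of a $k$-frame are parametrized by a compact manifold with corners of dimension $k(4N-3)$.

\begin{lemma}\label{jumps}
Suppose connections $A_i$ converge as in (I1), with total multiplicity $k'$. Suppose they are anti-self-dual on a fixed flat neighborhood of $I$. Then any sequence of $k$-frames for the $A_i$ has a subsequence converging almost everywhere to a $(k+k')$-frame for the limit.
\end{lemma}
\begin{proof}
The given jumps range over a compact space, so we may assume $k=0$. The limit is then parallel away from the bubble points. We show by induction on $\mu$ that its jump $U$ at a point of multiplicity $\mu$ has $\operatorname{rank}(U-1)\leq2\mu$. Such a $U$ is a product of $\mu$ allowed jumps.

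Let $M_i(r)$ be the holonomy around a half-disc of radius $r$ with diameter on $I$, centered at the point of $I$ closest to the center $x_i$ of (I2). Up to conjugacy and inversion, $U$ is the limit of $M_i(r)$ as $i\to\infty$ and then $r\to0$.

Suppose $\operatorname{dist}(x_i,I)/\lambda_i\to\infty$. Choose the half-discs pointing away from $x_i$. The curvature bound in (I2) then gives $U=1$.

Otherwise we may take $x_i\in I$. The same bound shows that $M_i(r)$ is within $C(r^2+R^{-2})$ of a conjugate of $M_i(R\lambda_i)$. By induction, for large $R$ the limit of $M_i(R\lambda_i)$ differs from a holonomy of the rescaled instanton by a matrix of rank at most $2\sum\mu_j$. By (I3), that holonomy differs from $1$ by a matrix of rank at most $2\mu'$. Rank cannot increase in a limit, so the claim follows.
\end{proof}

Fix a segment $I\subset\B$ disjoint from $B_0$. Using dilations about the center of $\B$, put $B_j=2^{-j}B_0$ and $I_J=2^{-J}I$. Given a $k$-frame $v$ along $I_J$, define sections $u_j$ over $B_j$, for $j=J,\dots,0$, by
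\[
u_J(x)=\int_0^1P_{I_J(s)\,x}\,v(s)\,ds,\qquad u_j(x)=\E\,P_{bx}\,u_{j+1}(b),
\]
where $b$ is uniform in $B_{j+1}$. Their values are contractions. We take $u=u_0$ in the forcing term.

\begin{prop}\label{solve}
For every $J$ there are $k\geq0$, a connection on the bundle with $c_2=-k$, and a $k$-frame along $I_J$, such that $F^+=\sigma^+$.
\end{prop}
\begin{proof}
Suppose not. Let $\mathcal M_k(\pi)$ be the space of solutions, modulo gauge, of
\begin{equation}\label{homotopy}
F^+=t\sigma^++\pi,\qquad t\in[0,1],
\end{equation}
where $c_2=-k$ and the connection comes with a $k$-frame. The perturbation $\pi$ is a finite sum of terms
\[
x\longmapsto\int_0^1\psi(s)\,\mathrm{Ad}\big(P_{I_J(s)\,x}\,v(s)\big)\,\omega(x)\,ds .
\]
Here $\psi$ is smooth, $\omega$ is a smooth $\su(N)$-valued self-dual form supported in a ball disjoint from $I_J$, and the transport is along segments in a convex chart containing $I_J$ and that ball. We may concentrate $\psi$ near any point where $v$ does not jump. So no nonzero element of a cokernel is orthogonal to all these perturbations.

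\textit{Dimension.} The gauge group acts freely on the pairs $(A,v_0)$. The right side of (\ref{homotopy}) is a smooth function of $A\in C^0$ and $v_0$, and is $C^1$ in the jumps. Its derivative in $A\in L^p_1$ is therefore compact. As $b_1(Z)=b^+(Z)=0$, the framed anti-self-duality equation has index $-4Nk$. Including $t$ and the jumps, the formal dimension of $\mathcal M_k(\pi)$ is
\[
-4Nk+k(4N-3)+1=1-3k.
\]

\textit{Compactness.} The right side is bounded in $L^\infty$, so $k$ and the energy are bounded. Consider a sequence of solutions, whose perturbations converge to $\pi$ in a finite-dimensional space. The solutions are anti-self-dual near $I_J$, so (I1) and Lemma \ref{jumps} apply. Apart from $I_J$ itself, the paths defining the right side miss the bubble points almost surely. By dominated convergence, the limit lies in $\mathcal M_{k+k'}(\pi)$. If $k'=0$, the right sides converge in $L^p$, so the convergence is strong.

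Three things follow. First, for small $\pi$ there is still no solution with $t=1$. Second, if $\mathcal M_{k'}(\pi)$ is empty for all $k'>k$, then $\mathcal M_k(\pi)$ is compact. Third, this emptiness persists under small changes of $\pi$ in any finite-dimensional space.

\textit{The count at $t=0$.} For $t=0$ and $\pi=0$, the solutions are the framed flat connections, with $k=0$. The trivial one is isolated and regular. We claim that the others contribute an even number of points after a small perturbation. If $Z$ is simply connected there are no others; this is the only case needed for Theorem \ref{main}.

In general they form a compact set $\mathcal R$. A circle in $\SU(N)$ with distinct weights acts on $\mathcal R$ without fixed points, because $H_1(Z;\Z)=0$. Choose a finite-dimensional invariant space $\mathcal V$ of perturbations that surjects onto the cokernels along $\mathcal R$. Near $\mathcal R$, the solutions with $\pi\in\mathcal V$ form a manifold of dimension $\dim\mathcal V$, with a fixed point free circle action and an equivariant map to $\mathcal V$. This manifold is orientable, since the framed configuration space has fundamental group $[Z,\SU(N)]=H^3(Z;\Z)=0$. The degree of the map near $0$ is the integral of the pullback of an equivariant Thom form with small support. It vanishes by the localization formula \cite[Chapter 7]{BGV}. This proves the claim.

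\textit{Conclusion.} Start with a small $\pi$ for which the solutions at $t=0$ are regular, and hence odd in number. Now proceed by descending induction on $k$. At each stage $\mathcal M_k(\pi)$ is compact, so finitely many perturbations surject onto all its cokernels. By the Sard--Smale theorem, an arbitrarily small change of $\pi$ makes $\mathcal M_k(\pi)$ empty if $k\geq1$. Here $C^1$ regularity suffices, as the formal dimension is negative. At the last stage we obtain a compact one-manifold $\mathcal M_0(\pi)$ with an odd number of boundary points, a contradiction.
\end{proof}

Next we check that averaging the frame costs no more than the energy.

\begin{lemma}\label{loss}
There is a constant $C_1$, depending only on $\B$, $B_0$ and $I$, with the following property. For every $\varepsilon>0$, one of the solutions given by Proposition \ref{solve} satisfies
\[
e^2\leq C_1(\|G\|^2+8\pi^2k)+\varepsilon.
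\]
\end{lemma}
\begin{proof}
Define $\ell_j$ and $V_j$ for $u_j$ as $\ell$ and $V$ were defined for $u$. Let $\mathcal E_j$ be the energy in the convex hull of $B_j\cup B_{j+1}$. These hulls have bounded overlap, and $F=G$ on $\B$. So $\sum\mathcal E_j\leq C\|G\|^2$.

Triangles with independent uniform vertices in $B_j$ or $B_{j+1}$ are spread, with a constant independent of $j$. Using triangles with two vertices in $B_j$, we get $V_j\leq C\mathcal E_j$ for $j<J$. Take $x$ uniform in $B_j$ and $b,b'$ uniform in $B_{j+1}$, all independent. The formula for a variance gives
\[
\ell_j-\ell_{j+1}=\tfrac12\,\E\,|P_{bx}u_{j+1}(b)-P_{b'x}u_{j+1}(b')|^2\leq V_{j+1}+C\mathcal E_j .
\]
Summing over $j$,
\[
\ell(u)+V(u)\leq\ell_J+V_J+C\|G\|^2 .
\]

Now let $J\to\infty$. Since $k$ and the energy are bounded, we may assume that $k$ is constant and that $\|G\|$ converges. Dilate by $2^J$. A subsequence converges as in (I1) to an instanton on $\R^4$ of charge $k''$, with total multiplicity $k'$, and
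\[
8\pi^2(k'+k'')\leq\lim\|G\|^2.
\]
By Lemma \ref{jumps}, the frames converge to a $(k+k')$-frame. By (I3), there is a subspace of $\C^N$ of codimension at most $2(k+k'+k'')$ that is unaffected by the jumps and is mapped into the trivial summand. On this subspace the limit of $u_J$ is a parallel isometry. Hence
\[
\limsup(\ell_J+V_J)\leq10(k+k'+k''),
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{force}]
Take $n\geq\max(2,4C_0C_1)$, and let $X$ be the corresponding thickening. It does not depend on $W$, $N$ or $g$. For a solution as in Lemma \ref{loss}, the form $G$ is anti-self-dual. By (\ref{null}),
\[
-\|G\|^2=\int\langle G\wedge G\rangle=8\pi^2k-2\int\langle F\wedge\sigma\rangle .
\]
Combining this with Lemma \ref{loss} and (\ref{key}), we find $e^2\leq\frac12(e+d)e+\varepsilon$. Hence $e\leq d+\sqrt{2\varepsilon}$. Letting $\varepsilon\to0$ in (\ref{dies}), we conclude that
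\[
|\gamma(g)-1|\leq2C_\gamma\max_j|R_j(g)-1|\qquad\text{for all }N\geq3\text{ and }g\in\SU(N)^m .
\]
By (\ref{sofic}), $\gamma$ dies under every homomorphism from $\Gamma$ to a sofic group.
\end{proof}

\vspace{0.5cm}
\section{Some balanced presentations}\label{examples}

In this section the letters are used afresh, and $[x,y]=xyx^{-1}y^{-1}$. Fix a finite presentation of $\Lambda$ and a word $w$. We first encode $\Lambda$ by relations of a single shape.

\begin{lemma}\label{encode}
One can compute words $g_1,\dots,g_L$ and a commutator $\hat w$ in letters $a,h_1,\dots,h_s$, where each $g_\nu$ has exponent sum zero in $a$, such that the relations
\begin{equation}\label{shape}
[a^3,\,g_\nu a^2g_\nu^{-1}]=1\qquad(1\leq\nu\leq L)
\end{equation}
have the following properties. If $w=1$ in $\Lambda$, they imply $\hat w=1$. If $\Lambda$ is sofic and $w\neq1$, they have a solution in a sofic group $H$ in which $a^6$ is central and $\langle a^6,\hat w\rangle\cong\Z^2$.
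\end{lemma}
\begin{proof}
Write $\Lambda*\langle u_0\rangle=\langle u_0,\dots,u_m\mid r_1,\dots,r_l\rangle$ with all generators of infinite order; for this, multiply the old generators by $u_0$. Put $\hat w=[w,u_0]$. If $w\neq1$, this has infinite order.

Using a new letter $h$ each time, let $Y_i$ be a conjugate $ha^3h^{-1}$ and $S_i$ a conjugate $ha^2h^{-1}$. Substitute $u_i=[Y_i,S_i]$. We impose the following relations.
\begin{itemize}
\item For all $i,j$ and $1\leq p\leq5$, each of $Y_i$ and $S_iY_iS_i^{-1}$ commutes with the conjugates by $a^p$ of $S_j$ and $Y_jS_jY_j^{-1}$.
\item For every relator $r$, the element $a^3$ commutes with $ra^2r^{-1}$.
\end{itemize}
Each relation is conjugate to one of the form (\ref{shape}). Multiplying $g_\nu$ on the right by a power of $a$ makes its exponent sum zero.

By the first family, the subgroup $U$ generated by the $u_i$ commutes with $a^pUa^{-p}$ for $1\leq p\leq5$. Write $r^{(p)}=a^pra^{-p}$. The second family gives $r(r^{(2)})^{-1}=r^{(3)}(r^{(5)})^{-1}$. So every relator is central in $U$. If $w=1$ in $\Lambda$, then $w$ is central in $U$, and $\hat w=1$.

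For the solution, amalgamate $\Lambda*\Z$ with groups $\langle Y_i\rangle*\langle S_i\rangle\cong\Z/2*\Z/3$ along $u_i=[Y_i,S_i]$. Take the wreath product of the result with $\Z/6=\langle\bar a\rangle$. Add stable letters $h$ that conjugate $\bar a^3$ to the $Y_i$ and $\bar a^2$ to the $S_i$ in the first factor. Finally, take the direct product with $\Z$, and put $a=(\bar a,1)$. All these steps preserve soficity.
\end{proof}

The next device supplies commuting elements while keeping a presentation balanced. Given words $\mu$ and $\epsilon$, introduce two new generators $y,y'$ and two relations
\[
\mu y\mu=y\mu y,\qquad\mu y'\mu=y'\mu y'.
\]
Then $z=(\mu y)^3$ and $z'=(\mu y')^3$ commute with $\mu$. Put
\[
D(\mu,\epsilon)=z\epsilon z^{-1}\,z'\epsilon z'^{-1}.
\]
This word commutes with $\mu$ if $\epsilon$ does, and is trivial if $\epsilon$ is. If $\mu=1$, then $y=y'=1$. Every occurrence of $D$ below has its own new generators and relations.

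\begin{lemma}\label{free}
Suppose $\mu,\epsilon$ generate a copy of $\Z^2$ in a sofic group, and $h$ commutes with $\mu$. Then the group embeds in a sofic group where the two relations have a solution with $D(\mu,\epsilon)=h$.
\end{lemma}
\begin{proof}
Amalgamate with $\langle\mu\rangle\times\langle s\rangle\cong\Z^2$ along $\langle\mu\rangle$. Add stable letters $z,z'$ that commute with $\mu$ and conjugate $\epsilon$ to $hs^{-1}$ and to $s$, respectively. In the three-strand braid group, a standard generator and the full twist generate $\Z^2$. Amalgamate two copies of this group along $\langle\mu,z\rangle$ and $\langle\mu,z'\rangle$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{groups}]
Start with generators $a,t$ and the relation $ta^2t^{-1}=a^3$. Put
\[
c=tat^{-1},\qquad b=a^{-1}cac^{-1},\qquad\epsilon=[a,b],\qquad\epsilon'=t^{-1}\epsilon t .
\]
Since $c^2=a^3$, the elements $b$ and $\epsilon$ commute with $a^3$, and $\epsilon'$ commutes with $a^2$. In Lemma \ref{encode}, substitute $h_i=D(a^6,\epsilon)$ for each $i$. Define
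\[
v_0=b\,D(a^6,\hat w),\qquad v_\nu=D(a^3,\epsilon)\,g_\nu\,D(a^2,\epsilon'),
\]
\[
R=v_0\,(t^{-1}v_1t)\cdots(t^{-L}v_Lt^L).
\]
Add one more generator $y_0$, and the relations
\[
Ry_0R=y_0Ry_0,\qquad t=(Ry_0)^3 .
\]
This is the presentation of $\Gamma_w$, and it is balanced. In the abelianization, $a$ vanishes, then the generators in the words $D$, then $R$, $y_0$ and $t$. So $\Gamma_w$ is perfect.

\textit{The relations (\ref{shape}) hold in $\Gamma_w$.} Every $v_\nu$ commutes with $a^6$. For $1\leq j\leq L$, it follows that $t^jv_\nu t^{-j}$ commutes with $\alpha=a^{3^{L+1}}$, and that $t^{-j}v_\nu t^j$ commutes with $\beta=a^{2^{L+1}}$. So $R$ commutes with $a^{6^{L+1}}$. It also commutes with $t$. A subgroup that contains $t$, and either $a^{2j}$ or $a^{3j}$, contains $a^j$. Hence $R$ commutes with $a$.

Conjugating by $t^\nu$, we can write $R=Av_\nu B$, where $A$ commutes with $\alpha$ and $B$ commutes with $\beta$. Then $\alpha$ commutes with $v_\nu B$. So $v_\nu^{-1}\alpha v_\nu=B\alpha B^{-1}$, which commutes with $\beta$. Modulo $a^6$ we have $\alpha\equiv a^3$ and $\beta\equiv a^{\pm2}$. Therefore $[a^3,v_\nu a^2v_\nu^{-1}]=1$. For $\nu\geq1$, the outer factors of $v_\nu$ drop out, and this is (\ref{shape}). For $\nu=0$ we have $A=1$, so $v_0$ itself commutes with $\beta$.

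\textit{Suppose $w=1$.} Then $\hat w=1$, so $v_0=b$. Thus $b$ commutes with $\beta$ and $a^3$, and hence with $a$. So $\epsilon=\epsilon'=1$. It follows that all the $h_i$, $g_\nu$ and $v_\nu$ with $\nu\geq1$ are trivial, and that $R=b$. In particular $b$ commutes with $c$.

From $c^2=a^3$ we get $cbc^{-1}=b^{-1}$, so $b^2=1$. Since $a$ commutes with $cac^{-1}$, we also have $b^3=a^{-3}ca^3c^{-1}=1$. Hence $R=b=1$. The remaining relations now kill $y_0$, $t$, $a$ and all the other generators, in this order.

\textit{Suppose $\Lambda$ is sofic and $w\neq1$.} Start from the sofic group
\[
\big(\langle a,t\mid ta^2t^{-1}=a^3\rangle\times\langle\omega\rangle\big)*_{\langle a\rangle}H ,
\]
where $\omega$ has infinite order and $H$ is given by Lemma \ref{encode}. Here $\langle a,c\rangle$ is the trefoil group, and $\epsilon$ has infinite order in its quotient $\Z/3*\Z/2$. So $\langle a^3,\epsilon\rangle$ and $\langle a^2,\epsilon'\rangle$ are both isomorphic to $\Z^2$. We enlarge the group repeatedly, keeping it sofic.

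First use Lemma \ref{free} to give the words $D(a^6,\epsilon)$ the values $h_i\in H$. Next, for each $\nu\geq1$, put $a_\nu=a^3g_\nu a^{-2}g_\nu^{-1}$. By (\ref{shape}) and the centrality of $a^6$ in $H$,
\[
a_\nu^3=a^3,\qquad a_\nu^2=g_\nu a^2g_\nu^{-1}.
\]
Add a stable letter $f_\nu$ that conjugates $a$ to $a_\nu$. Then $f_\nu$ commutes with $a^3$, and $g_\nu^{-1}f_\nu$ commutes with $a^2$. By Lemma \ref{free}, we may give the two outer factors of $v_\nu$ the values $f_\nu^{-1}$ and $g_\nu^{-1}f_\nu$. This makes $v_\nu=1$.

In the same way, give $D(a^6,\hat w)$ the value $b^{-1}\omega$, so that $R=\omega$. Finally, amalgamate a braid group along $\langle\omega,t\rangle\cong\Z^2$ to obtain $y_0$. All the relations of $\Gamma_w$ now hold in a sofic group in which $a\neq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite{Kha}, there is a finitely presented solvable, hence sofic, group $\Lambda$ with unsolvable word problem. Given a word $w$, we can list the Kirby diagrams of all thickenings $X$ of the presentation of $\Gamma_w$. For each of them put $Y=\partial X$ and consider $Y\#\bar Y$. It bounds the homology ball $X\natural\bar X$.

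If $w=1$, all these homology balls are contractible, so all these homology spheres have the given property.

If $w\neq1$, let $X$ be the thickening of Theorem \ref{force}. We claim that $Y\#\bar Y$ bounds no simply connected definite manifold. Suppose it does. Since $Y\#\bar Y$ has an orientation reversing diffeomorphism, we may take the filling to be negative definite. Attach a $3$-handle to separate the two summands, and cap off $\bar Y$ with $X$. The result $W$ is negative definite with boundary $Y$. It is simply connected, because $\pi_1(Y)$ surjects onto $\pi_1(X)$. By Theorem \ref{force}, every homomorphism from $\Gamma_w$ to a sofic group is then trivial, contradicting Proposition \ref{groups}.

Now suppose an algorithm decides the property. Run it on the homology spheres of the list, and in parallel search for a proof that $w=1$. Exactly one of two things happens: we find such a proof, or we find a homology sphere without the property. This solves the word problem in $\Lambda$, which is impossible.
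\end{proof}

\begin{proof}[Proof of Corollary \ref{list}]
Property (1) implies each of the others. For (3), blow up a contractible filling, and for (4), remove a ball from it.

Each property implies (2). For (3), the intersection form has rank one and is unimodular. For (4), note that $1/n$ surgery on a knot bounds the simply connected definite manifold given by $|n|$ parallel copies of the knot, all framed $+1$ or all framed $-1$. So Theorem \ref{main} applies in all four cases.

The last assertion holds because a simply connected filling of a homology sphere is contractible exactly when its second Betti number vanishes.
\end{proof}

\vspace{0.5cm}
\end{document}
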